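\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cl}{cl}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\Gm{\mathbb{G}_{\mathrm m}}
\newcommand\HH{\mathrm{H}}
\newcommand\PH{\mathrm{PH}}
\newcommand\CH{\mathrm{CH}}
\newcommand\cO{\mathcal{O}}
\newcommand\cF{\mathcal{F}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cV{\mathcal{V}}
\newcommand\MdR{\mathcal{M}^{*}}
\newcommand\MB{\mathcal{M}_{\mathrm B}}
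\newcommand\bT{\overline{T}}
\newcommand\hZ{\widehat{Z}}
\newcommand\kdR{\kappa_{\mathrm{dR}}}
\newcommand\kB{\kappa_{\mathrm B}}

\title{The purity conjecture for wild character varieties\\ on the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider meromorphic connections of rank $n$ on $\mathbb P^1$ with generic
formal types, at least one irregular pole, and regular semisimple leading terms
at the irregular poles. We prove that the Riemann--Hilbert map identifies the
pure part of the cohomology of the wild character variety with the cohomology of
the open de Rham space. This is Hausel's purity conjecture for these spaces.

We also show that the cohomology of the open de Rham space is pure, as
conjectured by Hausel, Wong and Wyss. We give a presentation of this ring over
$\ZZ$, which is at the same time a presentation of the Chow ring of the wild
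character variety. The proofs adapt Vernet's treatment of toric quiver
representations in higher depth: both spaces are generic fibers of moment maps
for a torus, taken modulo that torus, and we stratify them by graphs.
\end{abstract}

\section{Introduction}

Meromorphic connections on the trivial bundle over $\mathbb P^1$, with
prescribed formal types at the poles, are parametrized by a smooth affine
variety $\MdR$ called the open de Rham space \cite{Boa01}. Taking monodromy and
Stokes data defines a holomorphic map
\[
\nu:\MdR\longrightarrow\MB
\]
to another smooth affine variety, the (wild) character variety. This map is
transcendental, and the two varieties usually have different Betti numbers.
Hausel's purity conjecture \cite{Hau05} predicts that $\HH^\bullet(\MdR)$ is
exactly the pure part
\[
\PH^\bullet(\MB):=\bigoplus_j W_j\HH^j(\MB,\QQ)
\]
of the cohomology of $\MB$. For simple poles it was studied by Hausel, Letellier
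and Rodriguez-Villegas \cite{HLRV11}. Its counterpart for compact curves without
punctures, due to Hausel and Rodriguez-Villegas \cite{HRV08}, was recently
proved by Schiffmann and Vasserot \cite{SV26}.

This paper deals with irregular poles. In that setting Hausel, Mereb and Wong
\cite{HMW19} proposed a formula for the mixed Hodge polynomial of $\MB$. Hausel,
Wong and Wyss \cite{HWW23} computed the weight polynomial of $\MdR$ and showed
that it equals the pure part of the proposed formula. Their result is a
numerical test of the purity conjecture. It leaves two questions open: whether
the weight polynomial of $\MdR$ gives its Betti numbers, and whether these are
the dimensions of $\PH^\bullet(\MB)$. We answer both, in the setting of
\cite{HWW23}. Thus the rank and the number of poles are arbitrary, at least one
pole is irregular, the irregular poles have regular semisimple leading terms,
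the simple poles have semisimple residues, and the exponents are generic. The
precise hypotheses are in Section \ref{S:dR}.

\paragraph*{Cohomology of open de Rham spaces}

With a single irregular pole, $\MdR$ is a Nakajima quiver variety
\cite{Boa12,HY14}. Its cohomology is then pure \cite{CBVB04} and generated by
tautological classes \cite{MN18}. With several irregular poles, $\MdR$ is a
quiver variety with multiplicities \cite{HWW23}, and those results do not apply.
Purity for some other moduli spaces of quivers with multiplicities is proved in
\cite{HJV25}.

In Section \ref{S:taut} we define a ring $R$, the torus-equivariant cohomology
of a product of flag varieties, and an explicit ideal $\cJ\subset R$.

\begin{thm}\label{T:dR}
Tautological classes induce a ring isomorphism
$R/\cJ\simeq\HH^\bullet(\MdR,\ZZ)$. This ring is torsion-free, it vanishes in
odd degrees, and $\HH^{2j}(\MdR,\QQ)$ is pure of type $(j,j)$.
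\end{thm}

The purity statement was conjectured in \cite{HWW23}. It implies that the weight
polynomial computed there has non-negative coefficients.

\paragraph*{Pure cohomology of wild character varieties}

Our main result is the following.

\begin{thm}\label{T:main}
The Riemann--Hilbert map induces a ring isomorphism
\[
\nu^*:\PH^\bullet(\MB)\overset{\sim}{\longrightarrow}\HH^\bullet(\MdR,\QQ).
\]
Moreover, tautological classes induce an isomorphism
$R/\cJ\simeq\CH^\bullet(\MB)$ with the integral Chow ring, and the cycle class
map gives an isomorphism $\CH^\bullet(\MB)_\QQ\simeq\PH^{\bullet}(\MB)$.
\end{thm}

Together with the computation of \cite{HWW23} recalled above, this gives:

\begin{cor}
For these wild character varieties, the pure part of the mixed Hodge polynomial
is the one conjectured by Hausel, Mereb and Wong.
\end{cor}

Generation of the pure part by tautological classes is known for multiplicative
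quiver varieties \cite{MN21}, and there is a related result for irregular Higgs
bundles \cite{LL24}. Theorem \ref{T:main} also determines the relations. As far
as we know, it is new even when there is only one irregular pole.

\paragraph*{Methods}

We follow the strategy of Vernet \cite{Ver23}, who studied rank one
representations of quivers over $\CC[z]/(z^k)$, building on
\cite{CBVB04,AMRV22}. There, a generic fiber of the moment map lies over the
indecomposable representations, which are those whose support graph is
connected. Purity is then proved by deleting or contracting edges, one at a
time, until a spanning tree is left.

Framing the connection at one irregular pole reduces the gauge group to a torus,
and puts both $\MdR$ and $\MB$ in a similar situation. On the de Rham side, jets
of flags replace quiver representations. The decomposable locus is removed using
an argument of Duflot \cite{Duf83} and Atiyah--Bott \cite{AB83}, and the
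resulting presentation extends the one known for hypertoric varieties
\cite{HS02}. On the Betti side, we run a contraction-deletion algorithm along
the monodromy relation. It is a form of Deodhar's decomposition \cite{Deo85},
which Mellit \cite{Mel19} applied to tame character varieties in much the same
way. Only connected graphs meet the generic fiber, and spanning trees show that
$\CH^\bullet(\MB)$ is generated by $R$. Finally, the relations on the two sides
are matched by comparing fixed loci with attracting sets. This last step is an
elementary case of the theory of stable envelopes \cite{MO19}.

\paragraph*{Plan of the paper}

Section \ref{S:prelim} defines the two moduli spaces, the ring $R$ and the ideal
$\cJ$. Theorem \ref{T:dR} is proved in Section \ref{S:proofdR} and Theorem
\ref{T:main} in Section \ref{S:proofB}. In Section \ref{S:beyond} we compute
Betti numbers and list the cases that our method does not reach.

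\section{Preliminaries}\label{S:prelim}

Let $G=\GL_n(\CC)$, with Lie algebra $\mathfrak g$ and diagonal torus $T$. Let
$U$ and $U^-$ be the upper and lower unitriangular subgroups, with Lie algebras
$\mathfrak n$ and $\mathfrak n^-$. We put $\bT=T/\Gm$, where $\Gm$ denotes the
scalars. We view $W=S_n$ as the group of permutation matrices and write
$x^w=wxw^{-1}$. We set $[n]=\{1,\ldots,n\}$ and $\cO_k=\CC[z]/(z^k)$.

By an \emph{affine bundle} we mean a finite tower of torsors under vector
bundles. Such a map induces isomorphisms on cohomology and on Chow groups, and
the same holds equivariantly. If a torus acts on an affine bundle, then the
induced map on fixed loci is again an affine bundle.

\subsection{Open de Rham spaces}\label{S:dR}

We identify the dual of $\mathfrak{gl}_n(\cO_k)$ with the space of polar parts
$A=\sum_{j=1}^kA_jz^{-j}$, by $\langle A,\xi\rangle=\Res\Tr(A\xi)$. Fix distinct
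points $a_0,\ldots,a_m\in\CC$, where $m\ge0$, and integers $k_0\geq2$ and
$k_1,\ldots,k_m\geq1$. For each $i$, fix a polar part
$\Lambda^i=\sum_{j=1}^{k_i}\Lambda^i_jz^{-j}$ with diagonal coefficients. We
assume the following throughout.
\begin{itemize}
\item[(H1)] If $k_i\geq2$, the entries of $\Lambda^i_{k_i}$ are distinct. If
$k_i=1$, equal entries of $\Lambda^i_1$ are consecutive, and no two entries
differ by a non-zero integer.
\item[(H2)] We have $\sum_i\Tr\Lambda^i_1=0$. If $I_0,\ldots,I_m\subset[n]$ have
a common cardinality different from $0$ and $n$, then
$\sum_i\sum_{a\in I_i}(\Lambda^i_1)_{aa}\notin\ZZ$.
\end{itemize}
Let $L_i\subset G$ be the centralizer of $\Lambda^i_{k_i}$, so that $L_i=T$
whenever $k_i\geq 2$. Let $P_i=L_iU$ be the corresponding parabolic subgroup.
Let $\mathbb O_i$ be the coadjoint orbit of $\Lambda^i$ under
$\GL_n(\cO_{k_i})$. The open de Rham space is
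\[
\MdR=\Big\{(A^i)\in\prod_{i=0}^m\mathbb O_i\ \Big|\ \sum_iA^i_1=0\Big\}\Big/G.
\]
A point of $\MdR$ gives the connection $d-\sum_{i,j}A^i_j(z-a_i)^{-j}dz$ on the
trivial bundle.

A \emph{framing} at $a_i$ is an element $f_i\in G$ such that
$A^i_{k_i}=f_i\Lambda^i_{k_i}f_i^{-1}$. Adding a framing at every pole gives a
principal bundle $\widetilde{\mathcal M}^*\to\MdR$ under the group
$\mathbb L=(L_0\times\cdots\times L_m)/\Gm$.

\subsection{Wild character varieties}\label{S:B}

Put $r_i=k_i-1$ and $\tau_i=\exp(2\pi\sqrt{-1}\,\Lambda^i_1)$. Consider tuples
$(g_i,S^i_1,\ldots,S^i_{2r_i})_{0\le i\le m}$, with $g_i\in G$, with
$S^i_j\in U$ for $j$ odd and $S^i_j\in U^-$ for $j$ even, such that
\begin{equation}\label{E:rel}
\Phi_0\Phi_1\cdots\Phi_m=1,\qquad
\Phi_i:=g_i\,\tau_i\,S^i_1\cdots S^i_{2r_i}\,g_i^{-1}.
\end{equation}
The group $G$ acts by left multiplication on all the $g_i$, and we call the
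quotient $\widetilde{\mathcal M}_{\mathrm B}$. An element $l\in L_i$ acts by
$(g_i,S^i_j)\mapsto(g_il,l^{-1}S^i_jl)$. The wild character variety is
$\MB=\widetilde{\mathcal M}_{\mathrm B}/\mathbb L$. It is a smooth affine
variety, and the quotient map is a principal bundle \cite{Boa07,HMW19}. By (H2),
\begin{equation}\label{E:gen}
\prod_{i=0}^m\prod_{a\in I_i}(\tau_i)_{aa}\neq1
\qquad\text{whenever }0<\#I_0=\cdots=\#I_m<n.
\end{equation}

We use one analytic fact \cite{Boa01,Boa07}: \emph{taking monodromy data defines
a holomorphic $\mathbb L$-equivariant map
$\widetilde{\mathcal M}^*\to\widetilde{\mathcal M}_{\mathrm B}$.} Here paths
between the poles are fixed, and the diagonal entries at each irregular pole are
ordered so that the Stokes matrices are triangular. Equivariance holds because,
by (H1), a framing extends uniquely to a formal gauge transformation to the
normal form. It therefore determines canonical local solutions, and replacing
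$f_i$ by $f_il$ multiplies these solutions by $l$. The induced map on quotients
is $\nu$.

\subsection{Tautological classes}\label{S:taut}

Let
\[
\cF=\prod_{i=1}^mG/P_i,\qquad
R=\HH^\bullet_{\bT}(\cF,\ZZ)=\CH^\bullet_{\bT}(\cF).
\]
The two framed spaces map to $G^m$, by $(f_0^{-1}f_i)_{i\geq 1}$ and
$(g_0^{-1}g_i)_{i\geq 1}$ respectively. We have
$[G^m/\mathbb L]=[(\prod_{i\geq1}G/L_i)/\bT]$, and $G/L_i\to G/P_i$ is an affine
bundle. Pulling back therefore gives ring homomorphisms
\[
\kdR:R\to\HH^\bullet(\MdR,\ZZ),\qquad \kB:R\to\CH^\bullet(\MB).
\]

\begin{lem}\label{L:compat}
We have $\nu^*\circ\cl\circ\,\kB=\kdR$, where $\cl$ is the cycle class map.
\end{lem}

\begin{proof}
The ring $R$ is generated by the characters of $\bT$ and the Chern classes of
the graded pieces of the universal flags. So
$\HH^\bullet(\mathrm B\mathbb L,\ZZ)\to R$ is onto. On
$\HH^\bullet(\mathrm B\mathbb L,\ZZ)$, the maps $\kdR$ and $\cl\circ\,\kB$ give
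the characteristic classes of the two principal $\mathbb L$-bundles. The first
bundle is the pullback of the second under $\nu$.
\end{proof}

Consider the $\bT$-equivariant vector bundle
\[
\cV=(\mathfrak n^-)^{\oplus(k_0-2)}\oplus
\bigoplus_{i=1}^m(\mathrm T_{G/P_i})^{\oplus k_i}
\]
on $\cF$. For $\emptyset\neq I\subsetneq[n]$, let $\rho_I:\Gm\to T$ be the
cocharacter with weight $1$ on $I$ and weight $0$ elsewhere. Let $F$ be a
connected component of $\cF^{\rho_I}$; it is a product of flag varieties. Let
$e_{I,F}\in\HH^\bullet_{\bT}(F,\ZZ)$ be the Euler class of the summand of
$\cV|_F$ on which $\rho_I$ has non-zero weights.

\begin{df}
Let $\cJ_{I,F}\subset R$ be the ideal of classes that restrict to a multiple of
$e_{I,F}$ on $F$ and to zero on the other components of $\cF^{\rho_I}$. We set
$\cJ=\sum_{I,F}\cJ_{I,F}$.
\end{df}

The ring $R$ is free over $\HH^\bullet(\mathrm B\bT,\ZZ)$. By the localization
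theorem, a class in $R$ is therefore determined by its restriction to
$\cF^{\rho_I}$.

\subsection{Chow groups and weights}\label{S:weights}

We use Chow groups and refined Gysin maps as in \cite{Ful98}, and their
equivariant versions as in \cite{EG98}. For a variety $X$, put
$\mathrm P_\bullet(X)=\bigoplus_jW_{-j}\HH_j^{\mathrm{BM}}(X,\QQ)$. For smooth
$X$, Poincar\'e duality identifies this with $\PH^\bullet(X)$. The following
facts are standard; compare \cite{Tot14}.
\begin{itemize}
\item[(C1)] For $X'\subset X$ closed, the sequence
$\mathrm P_\bullet(X')\to\mathrm P_\bullet(X)\to
\mathrm P_\bullet(X\setminus X')\to0$
is exact, because $\HH_j^{\mathrm{BM}}$ has weights $\geq-j$. The same sequence
is exact for Chow groups.
\item[(C2)] For $X=\mathbb A^a\times\Gm^b$, both $\CH_\bullet(X)$ and
$\mathrm P_\bullet(X)$ are generated by the fundamental class.
\item[(C3)] Let $X\to M$ be a principal $\bT$-bundle with $M$ smooth. Then
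$\CH^\bullet(X)$ and $\PH^\bullet(X)$ are the quotients of $\CH^\bullet(M)$ and
$\PH^\bullet(M)$ by the ideals generated by the first Chern classes of the
characters of $\bT$. This follows from (C1), by removing the zero section from
one line bundle at a time.
\end{itemize}

\section{Open de Rham spaces and indecomposable jets of flags}\label{S:proofdR}

\subsection{The generic fiber of the moment map}

For $i\geq1$, put $\Gamma_i=\GL_n(\cO_{k_i})$ and $H_i=P_i(\cO_{k_i})$. At the
pole $a_0$, put
\[
\Gamma_0=\{g\in\GL_n(\cO_{k_0})\mid g\bmod z\in T\},\qquad
H_0=\{g\in\Gamma_0\mid g\bmod z^{k_0-1}\text{ is upper triangular}\}.
\]
Each $H_i$ is the unit group of an associative algebra $\mathfrak h_i$. Taking
the block diagonal part is an algebra homomorphism
$\mathfrak h_i\to\mathfrak l_i(\cO_{k_i})$, where $\mathfrak l_i$ is the Lie
algebra of $L_i$. For $i=0$ this holds because the entries above the diagonal
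are divisible by $z$ and those below it by $z^{k_0-1}$.

Let $N_i$ be the coadjoint $\Gamma_i$-orbit of the restriction of $\Lambda^i$ to
the Lie algebra of $\Gamma_i$. Thus $N_i=\mathbb O_i$ for $i\geq1$. Set
\[
N=\prod_{i=0}^mN_i,\qquad Y=\prod_{i=0}^m\Gamma_i/H_i .
\]
The torus $T$ lies in every $\Gamma_i$, and we let $\mu:N\to\mathfrak t^\vee$ be
the sum of the restrictions to its Lie algebra $\mathfrak t$. The next lemma is
a form of Boalch's decoupling lemma \cite{Boa01}.

\begin{lem}\label{L:decouple}
We have $\MdR\simeq\mu^{-1}(0)/\bT$.
\end{lem}

\begin{proof}
Write $k=k_0$. Using $G$, we normalize $A^0_k=\Lambda^0_k$. The remaining
symmetry group is $T$, and $A^0$ now ranges over $\Gamma_0\cdot\Lambda^0$.
Conjugation by $1+z^{k-1}\xi$ adds $[\xi,\Lambda^0_k]z^{-1}$ to $A^0$, and by
(H1) every off-diagonal residue arises in this way. Restricting to the Lie
algebra of $\Gamma_0$ forgets exactly the off-diagonal part of $A^0_1$. So $A^0$
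amounts to a point of $N_0$ and an arbitrary off-diagonal residue. The
off-diagonal part of the equation $\sum_iA^i_1=0$ determines that residue, and
the diagonal part is $\mu=0$.
\end{proof}

For $i\geq1$, the factor $\Gamma_i/H_i$ is the space of $(k_i-1)$-jets of
$G/P_i$. The factor $\Gamma_0/H_0$ is $T$-equivariantly isomorphic to
$\bigoplus_{j=1}^{k_0-2}z^j\mathfrak n^-$. Hence $Y\to\cF$ is an affine bundle,
so that $\HH^\bullet_{\bT}(Y,\ZZ)=R$. The tangent bundle of $Y$ has the same
class in equivariant $K$-theory as the pullback of $\cV$.

Let $y=(g_iH_i)\in Y$. Its stabilizer in $T$ is the unit group of the subalgebra
\[
\mathfrak t_y=\{\xi\in\mathfrak t\mid
g_i^{-1}\xi g_i\in\mathfrak h_i\text{ for all }i\}.
\]
A unital subalgebra of $\mathfrak t$ is spanned by the idempotents $1_I$, where
$I$ runs over the blocks of a partition $\Pi$ of $[n]$. We write $T_\Pi$ for its
unit group, and $Y_\Pi$ for the set of points of $Y$ with stabilizer $T_\Pi$. We
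call $y$ \emph{indecomposable} if $\Pi$ has one block. These points form an open
subset $Y^\circ$, on which $\bT$ acts freely. The following proposition is the
analog of the description of generic moment map fibers in \cite{CBVB04,Ver23}.

\begin{prop}\label{P:fiber}
There is a $T$-equivariant affine bundle $\mu^{-1}(0)\to Y^\circ$. It identifies
$\kdR$ with the restriction map
$\HH^\bullet_{\bT}(Y,\ZZ)\to\HH^\bullet_{\bT}(Y^\circ,\ZZ)$.
\end{prop}

\begin{proof}
By (H1), the operator $\mathrm{ad}(z^{k_i}\Lambda^i)$ is invertible on the
$\cO_{k_i}$-span of the root spaces outside $\mathfrak l_i$. So the stabilizer
of the base point of $N_i$ is $L_i(\cO_{k_i})$ for $i\geq1$, and it is
$T(\cO_{k_0})(1+z^{k_0-1}\mathfrak g)$ for $i=0$. In both cases it is contained
in $H_i$.

The functional $\Lambda^i$ vanishes on $[\mathfrak h_i,\mathfrak h_i]$, so
$H_i\cdot\Lambda^i\subset\Lambda^i+\mathfrak h_i^\perp$. The two sides have the
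same dimension, namely $k_i\dim G/P_i$ for $i\geq1$ and $(k_0-2)\binom n2$ for
$i=0$. The left side is an orbit of the unipotent radical of $H_i$, so it is
closed. The two sides are therefore equal, and
$N_i=\Gamma_i\times^{H_i}(\Lambda^i+\mathfrak h_i^\perp)$. It follows that
$N\to Y$ is a torsor under $\mathrm T^*Y$.

On the fiber over $y=(g_iH_i)$, the map $\mu$ is affine. Its linear part is the
transpose of the action map $\mathfrak t\to\mathrm T_yY$, so the image of the
linear part is $\mathfrak t_y^\perp$. For $\xi\in\mathfrak t_y$, the function
$\langle\mu,\xi\rangle$ is constant on this fiber, with value
$\sum_i\langle\Lambda^i,g_i^{-1}\xi g_i\rangle$.

Take $\xi=1_I\in\mathfrak t_y$. The block diagonal part of $g_i^{-1}1_Ig_i$ is
an idempotent of rank $\#I$ in $\mathfrak l_i(\cO_{k_i})$. If $k_i\geq2$, it is
a diagonal matrix with entries $0$ and $1$. If $k_i=1$, the matrix $\Lambda^i_1$
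is scalar on each block. In both cases
$\langle\Lambda^i,g_i^{-1}1_Ig_i\rangle$ is a sum of $\#I$ diagonal entries of
$\Lambda^i_1$. By (H2), the sum over $i$ vanishes if and only if $I=[n]$.

Thus $\mu^{-1}(0)$ misses the fibers over decomposable points. Over $Y^\circ$ it
is a torsor under the kernel of the surjection
$\mathrm T^*Y^\circ\to Y^\circ\times(\mathfrak t/\CC)^\vee$. Finally, the
composite $\mu^{-1}(0)\to Y\to\cF$ is the map $(f_iP_i)_{i\geq1}$ for the
framing $f_0=1$, which gives the statement about $\kdR$.
\end{proof}

\subsection{Removing the decomposable locus}

Let $X$ be either $Y$ or the fixed locus of some $T_\Pi$ in $Y$; it is smooth.
Put $X_\Pi=X\cap Y_\Pi$, and let $X_{\geq j}$ be the closed subset of points
whose partition has at least $j$ blocks.

\begin{lem}\label{L:Duflot}
For any coefficient ring and any $j$, the Gysin sequence is a short exact
sequence
\[
0\to\bigoplus_{\#\Pi=j}\HH^{\bullet-2c}_{\bT}(X_\Pi)\to
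\HH^\bullet_{\bT}(X\setminus X_{\geq j+1})\to
\HH^\bullet_{\bT}(X\setminus X_{\geq j})\to0 .
\]
Here $c$ is the codimension of $X_\Pi$ in $X$, a locally constant function on
$X_\Pi$.
\end{lem}

\begin{proof}
The $X_\Pi$ with $\#\Pi=j$ are disjoint smooth closed subvarieties of
$X\setminus X_{\geq j+1}$, because $X_\Pi$ is the fixed locus of $T_\Pi$ there.
It suffices to show that the Gysin map is injective. By the self-intersection
formula, this holds if the Euler class of the normal bundle of each component
$X'$ of $X_\Pi$ is not a zero divisor.

Split $\bT=(T_\Pi/\Gm)\times T'$. Then
$\HH^\bullet_{\bT}(X')=\HH^\bullet_{T'}(X')[u_1,\ldots,u_{j-1}]$, where the
$u_a$ are ratios of the block entries of $T_\Pi$ to the last one. The weights of
$T_\Pi$ on the normal bundle are non-zero restrictions of roots, so they have
the form $\pm u_a$ or $u_a-u_b$. The Euler class is the product $p(u)$ of these
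weights, plus terms of positive degree in $\HH^\bullet_{T'}(X')$. The polynomial
$p$ has leading coefficient $\pm1$ for the lexicographic order, so it is not a
zero divisor. Looking at the terms of lowest degree in $\HH^\bullet_{T'}(X')$,
we see that the Euler class is not a zero divisor either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dR}]
By Lemma \ref{L:Duflot}, the map
$\HH^\bullet_{\bT}(Y)\to\HH^\bullet_{\bT}(Y^\circ)$ is onto for any coefficient
ring. By Proposition \ref{P:fiber}, $\kdR$ is onto, and $\MdR$ has no odd
cohomology with coefficients in $\ZZ$ or in any $\mathbb F_p$. So
$\HH^\bullet(\MdR,\ZZ)$ is torsion-free. It is generated by Chern classes of
algebraic vector bundles, so $\HH^{2j}$ is pure of type $(j,j)$.

It remains to compute the kernel of $\kdR$. Applied to $X=Y^{T_\Pi}$, Lemma
\ref{L:Duflot} shows that every class on $Y_\Pi$ extends to $Y^{T_\Pi}$. Suppose
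that $c\in R$ vanishes on $Y\setminus Y_{\geq j}$ for some $j\geq2$. Then we can
subtract Gysin images of classes on the $Y^{T_\Pi}$ with $\#\Pi=j$, so that the
difference vanishes on $Y\setminus Y_{\geq j+1}$. By induction, $\ker\kdR$ is
contained in the sum of the Gysin images of the $Y^{T_\Pi}$ with $\#\Pi\geq2$.
Each of these fixed loci lies in some $Y^{\rho_I}$, and $Y^{\rho_I}$ is disjoint
from $Y^\circ$. Hence $\ker\kdR$ is the sum of the Gysin images of the
$Y^{\rho_I}$.

The components of $Y^{\rho_I}$ are affine bundles over the components $F$ of
$\cF^{\rho_I}$. The normal bundle of the component over $F$ has Euler class
$e_{I,F}$. So the Gysin image of $b\in\HH^\bullet_{\bT}(F,\ZZ)$ restricts to
$b\,e_{I,F}$ on $F$ and to zero on the other components. These classes make up
$\cJ_{I,F}$, and therefore $\ker\kdR=\cJ$.
\end{proof}

\section{Pure cohomology of wild character varieties}\label{S:proofB}

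\subsection{Reduction to a torus}

We normalize $g_0=1$ in \eqref{E:rel} and eliminate the matrices $S^0_1$ and
$S^0_2$. Put
\[
\mathcal C_i=G\times^{L_i}(U\times U^-)^{r_i},\qquad
\hZ=(U\times U^-)^{r_0-1}\times\prod_{i=1}^m\mathcal C_i .
\]
The first factor of $\hZ$ records $S^0_3,\ldots,S^0_{2r_0}$. The torus $T$ acts
on it by conjugation, and on $\mathcal C_i$ by left multiplication. The variety
$\hZ$ is smooth and affine, and it is an affine bundle over $\cF$. The map
\[
\Phi=S^0_3\cdots S^0_{2r_0}\,\Phi_1\cdots\Phi_m:\hZ\to G
\]
is $T$-equivariant, where $T$ acts on $G$ by conjugation. Equation \eqref{E:rel}
reads $\Phi=(S^0_2)^{-1}(S^0_1)^{-1}\tau_0^{-1}$. It has a solution
$(S^0_1,S^0_2)$, necessarily unique, exactly when $\Phi\in U^-\tau_0^{-1}U$.

Let $Z=\Phi^{-1}(U^-TU)$, an open subset of $\hZ$. Taking the $T$-component of
$\Phi$ defines a map
\[
\mu_{\mathrm B}:Z\to T^1:=
\Big\{h\in T\ \Big|\ \det h=\prod_{i\geq1}\det\tau_i\Big\}.
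\]
Put $\tau=\tau_0^{-1}$, which lies in $T^1$ by (H2), and
$Z_\tau=\mu_{\mathrm B}^{-1}(\tau)$. Then
\[
\MB=Z_\tau/\bT,
\]
and $\kB$ is the restriction map
$R=\CH^\bullet_{\bT}(\hZ)\to\CH^\bullet_{\bT}(Z_\tau)$. The subvariety $Z_\tau$
is closed in $\hZ$, since it is defined by prescribing the leading principal
minors of $\Phi$.

\subsection{Generators}

For a root $\beta=(a,b)$, put $x_\beta(c)=1+cE_{ab}$. For $c\neq0$, let
$n_\beta(c)$ be the monomial matrix with entries $c$ at $(a,b)$, $-c^{-1}$ at
$(b,a)$, and $1$ on the diagonal outside $\{a,b\}$. Then
\begin{equation}\label{E:sl2}
x_\beta(c)=x_{-\beta}(c^{-1})\,n_\beta(c)\,x_{-\beta}(c^{-1}),\qquad
n_\beta(c)=\beta^\vee(c)\,n_\beta(1).
\end{equation}

A \emph{gallery} is a sequence $v_0,\ldots,v_l\in W$ in which each
$v_{j-1}^{-1}v_j$ is a simple reflection. Let $\beta_j$ be the unique root of
$U^{v_{j-1}}$ that is not a root of $U^{v_j}$. For a gallery of minimal length
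from $v$ to $v'$, the map
\begin{equation}\label{E:gallery}
\mathbb A^l\to U^v\cap(U^-)^{v'},\qquad
(c_j)\mapsto x_{\beta_1}(c_1)\cdots x_{\beta_l}(c_l)
\end{equation}
is an isomorphism \cite[\S8.2--8.3]{Spr98}.

For $1\leq i\leq m$, fix a Schubert cell $Uw_iP_i/P_i$, with $w_i$ of minimal
length in its coset. Let $\hZ_{\mathbf w}\subset\hZ$ be the preimage of the
product of these cells.

\begin{lem}\label{L:word}
The variety $\hZ_{\mathbf w}$ is an affine space. There are coordinates on it
and a gallery from $1$ to $1$ such that $\Phi$ is an ordered product of factors
of the following three kinds.
\begin{itemize}
\item[(a)] One factor $x_{\beta_j}(c_j)$ for each step of the gallery, in order.
Here $c_j$ is a coordinate that does not occur in the earlier factors.
\item[(b)] The constant factors $\tau_i^{w_i}$, once for each $1\leq i\leq m$.
\item[(c)] Factors with values in $U$, which occur when the gallery is at $1$.
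They depend only on earlier coordinates and on new coordinates of their own.
\end{itemize}
\end{lem}

\begin{proof}
Let $w_\circ$ be the longest element of $W$. By \eqref{E:gallery}, a pair of
Stokes matrices in $U\times U^-$ is a product of factors of kind (a) along a
gallery $1\to w_\circ\to1$. This deals with $S^0_3\cdots S^0_{2r_0}$.

Now consider $\Phi_i$ for $i\geq1$, and drop the index $i$. Let $U_P$ be the
unipotent radical of $P$. Over the Schubert cell, a point of $G/L$ has a unique
representative $g=uwy$ with $u\in U\cap(U^-)^w$ and $y\in U_P$. Then
\[
\Phi_i=u\,\big(y\,\tau\,S_1\cdots S_{2r}\,y^{-1}\big)^w\,u^{-1}.
\]
We change coordinates so that the expression in parentheses becomes
$\tau S_1\cdots S_{2r}v$, with $v\in U_P$ free. If $r>0$, we have $U_P=U$; we
replace $S_1$ by $\tau^{-1}y\tau S_1$ and put $v=y^{-1}$. If $r=0$, we put
$v=\tau^{-1}y\tau y^{-1}$. This is an automorphism of the variety $U_P$, because
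$L$ is the centralizer of $\tau$ by (H1).

As $w$ is minimal in its coset, we have $U_P^w\cap U^-=U^w\cap U^-$. So we can
write uniquely $v^w=v'v''$ with $v'\in U^w\cap U^-$ and $v''\in U_P^w\cap U$.
This gives
\[
\Phi_i=u\cdot\tau^w\cdot S_1^w\cdots S_{2r}^w\cdot v'\cdot(v''u^{-1}).
\]
By \eqref{E:gallery}, the factor $u$ follows a gallery $1\to w$. Each pair of
Stokes factors follows a gallery $w\to ww_\circ\to w$, and $v'$ follows a
gallery $w\to1$. The last factor is of kind (c).
\end{proof}

We now read this product from left to right. Each factor of kind (a) is either
absorbed, or it offers an edge on the vertex set $[n]$. The edge is deleted if
its coordinate vanishes and is kept if its coordinate is invertible.

\begin{prop}\label{P:cells}
The variety $\hZ$ has a partition into locally closed cells $C_1,\ldots,C_s$
such that every union $C_1\cup\cdots\cup C_j$ is closed. Each cell $C$ lies in
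some $\hZ_{\mathbf w}$ and has the following form. There are roots
$(\beta_e)_{e\in E}$, an isomorphism $C\simeq\mathbb A^a\times\Gm^E$ with
coordinates $(c_e)$ on the second factor, and a factorization
\[
\Phi|_C=p\cdot\eta\cdot p'
\]
with morphisms $p:C\to U^-$ and $p':C\to U$. Here $\eta$ is the product, in some
fixed order, of the matrices $\tau_i^{w_i}$ for $1\leq i\leq m$ and
$n_{\beta_e}(c_e)$ for $e\in E$.
\end{prop}

\begin{proof}
Ordering the Schubert cells compatibly with closure, we reduce to
$\hZ_{\mathbf w}$. We prove the analogous statement for each partial product
$\Psi$ in Lemma \ref{L:word}, on the affine space of the coordinates that have
occurred so far. The only change is that $p'$ takes values in $U^v$, where $v$
is the current position of the gallery. The empty product is trivial.

Suppose that $\Psi=p\eta p'$ on a cell $C$. The permutation $\sigma$ underlying
$\eta$ is constant on $C$. A factor of kind (b) normalizes $U^v$ and is absorbed
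into $\eta$. A factor of kind (c) is absorbed into $p'$, and $C$ is multiplied
by an affine space.

Consider a factor $x_\beta(c)$ of kind (a), moving the gallery from $v$ to $v'$.
The group $U^v$ is the semidirect product of the root group of $\beta$ and the
normal subgroup $U^v\cap U^{v'}$. Hence
\[
p'\,x_\beta(c)=x_\beta(c')\,p'',\qquad p''\in U^v\cap U^{v'},
\]
where $c'-c$ is a regular function on $C$. We use $c'$ as the new coordinate on
$C\times\mathbb A^1$. There are three cases.
\begin{enumerate}
\item If $\sigma(\beta)<0$, then $\eta x_\beta(c')\eta^{-1}\in U^-$ is absorbed
into $p$. The new cell is $C\times\mathbb A^1$.
\item If $\sigma(\beta)>0$ and $c'=0$, the product is $p\eta p''$. The new cell
is $C\times\{0\}$.
\item If $\sigma(\beta)>0$ and $c'\neq0$, we apply \eqref{E:sl2}. The left
factor $x_{-\beta}(1/c')$ is absorbed into $p$, since $\sigma(-\beta)<0$. The
right factor lies in $U^{v'}$ and is absorbed into $p''$. So $\eta$ is replaced
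by $\eta\,n_\beta(c')$. The new cell is $C\times\Gm$, and $\beta$ is added to
the list of roots.
\end{enumerate}
We keep the previous order of the cells, and we put the cell of case 2 just
before that of case 3. Then initial unions remain closed.
\end{proof}

A cell $C$ lies in $Z$ if $\eta$ is diagonal, and it is disjoint from $Z$
otherwise. In the first case $\mu_{\mathrm B}|_C=\eta$. Let $\Gamma_C$ be the
graph on $[n]$ with one edge $\{a,b\}$ for each root $\beta_e=(a,b)$.

\begin{lem}\label{L:tree}
Let $C\subset Z$ be a cell. If $\Gamma_C$ is disconnected, then
$C\cap Z_\tau=\emptyset$. If $\Gamma_C$ is connected, then
$\mu_{\mathrm B}:C\to T^1$ is a trivial fibration with fiber
$\mathbb A^a\times\Gm^{\#E-n+1}$.
\end{lem}

\begin{proof}
Suppose that $I\neq[n]$ is the vertex set of a component of $\Gamma_C$. Every
factor of $\eta$ is block diagonal for $I$ and its complement, and the $I$-block
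of each $n_{\beta_e}(c_e)$ has determinant $1$. So
\[
\prod_{a\in I}\eta_{aa}=\prod_{i\geq1}\prod_{a\in I}(\tau_i^{w_i})_{aa}.
\]
By \eqref{E:gen}, this implies $\eta\neq\tau_0^{-1}$.

Suppose that $\Gamma_C$ is connected. Order $E$ as in the product $\eta$, and
put $\gamma_e=\big(\prod_{e'<e}s_{\beta_{e'}}\big)(\beta_e)$. Using
\eqref{E:sl2} and moving the factors $\beta_e^\vee(c_e)$ to the left, we get
\[
\eta=\prod_{e\in E}\gamma_e^\vee(c_e)\cdot h
\]
for a constant $h\in T^1$. By induction on $e$, the reflections $s_{\gamma_e}$
generate the same group as the $s_{\beta_e}$, which is $S_n$. So the graph with
edges $\gamma_e$ is connected. Choose a spanning tree in it. The coroots of this
tree form a basis of the cocharacter lattice of $T\cap\mathrm{SL}_n$. We may
therefore use $\eta\in T^1$ as a coordinate in place of the $n-1$ coordinates
$c_e$ of the tree.
\end{proof}

\begin{prop}\label{P:gen}
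The map $\kB:R\to\CH^\bullet(\MB)$ is onto, and so is
$\cl\circ\,\kB:R_\QQ\to\PH^\bullet(\MB)$.
\end{prop}

\begin{proof}
By Lemma \ref{L:tree}, each point of $Z_\tau$ lies in a cell on which
$\mu_{\mathrm B}$ is a submersion. So $\mu_{\mathrm B}$ is smooth along
$Z_\tau$.

For a locally closed subvariety $X\subset Z$, the inclusion
$\{\tau\}\subset T^1$ gives a refined Gysin map
$\tau^!:\CH_\bullet(X)\to\CH_{\bullet-n+1}(X\cap Z_\tau)$. It commutes with
closed pushforward and open restriction \cite[Thm.~6.2]{Ful98}. If $X$ is a
cell, then $\tau^!$ is onto, by Lemma \ref{L:tree} and (C2). By (C1) and
induction along the filtration of Proposition \ref{P:cells}, it is onto for
$X=Z$. For $X=Z$ it is the restriction to the smooth subvariety $Z_\tau$. The
same induction shows that $\PH^\bullet(Z_\tau)$ is spanned by algebraic classes.

Since $R\to\CH^\bullet(\cF)=\CH^\bullet(\hZ)\to\CH^\bullet(Z)$ is onto, we
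conclude that $R$ surjects onto $\CH^\bullet(Z_\tau)$ and that $R_\QQ$ surjects
onto $\PH^\bullet(Z_\tau)$. Now apply (C3) to $Z_\tau\to\MB$. The characters of
$\bT$ have positive degree and lie in $R$, so the graded Nakayama lemma gives
both statements.
\end{proof}

\subsection{Relations}

The ideal $\cJ$ was obtained from fixed loci in $Y$. We now obtain it from
attracting sets in $\hZ$, which has twice the dimension of $Y$.

\begin{prop}\label{P:rel}
We have $\kB(\cJ)=0$.
\end{prop}

\begin{proof}
Fix $I$, and write $\rho=\rho_I$. We first show that $Z_\tau$ has no
$\rho$-fixed point. At such a point, $\Phi$ and $S^0_3,\ldots,S^0_{2r_0}$
commute with $\rho$. By uniqueness, so do $S^0_1$ and $S^0_2$. For $i\geq1$, the
cocharacter $g_i^{-1}\rho g_i$ takes values in $L_i$ and commutes with $\tau_i$
and with the unipotent matrices $S^i_j$. Hence every $\Phi_i$, including
$\Phi_0$, preserves $\CC^I$, and its determinant on $\CC^I$ is a product of
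$\#I$ diagonal entries of $\tau_i$. Taking determinants on $\CC^I$ in
\eqref{E:rel} contradicts \eqref{E:gen}.

Let $F$ be a component of $\cF^\rho$, and let $\hZ_F$ be the component of
$\hZ^\rho$ over it. Put
\[
\hZ_F^+=\{x\in\hZ\mid\lim_{s\to0}\rho(s)x\text{ exists and lies in }\hZ_F\}.
\]
Since $\hZ$ is smooth and affine, $\hZ_F^+$ is a smooth closed $T$-stable
subvariety, and the limit map $\hZ_F^+\to\hZ_F$ is a morphism \cite{BB73}. The
normal bundle of $\hZ_F^+$, restricted to $\hZ_F$, is the part of
$\mathrm T\hZ$ of negative $\rho$-weight. As $Z_\tau$ is closed, $T$-stable and
without $\rho$-fixed points, it is disjoint from $\hZ_F^+$.

In equivariant $K$-theory, the tangent bundle of $\hZ$ is the pullback of
$\cV+\cV^\vee$. Indeed, the first factor of $\hZ$ contributes
$(k_0-2)(\mathfrak n^-+\mathfrak n)$. The factor $\mathcal C_i$ contributes
$\mathrm T_{G/P_i}+\mathrm T^\vee_{G/P_i}$ once for $G/L_i$, and once for each
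of its $k_i-1$ pairs of Stokes matrices. Let $\cV^{>0}$ and $\cV^{<0}$ be the
parts of $\cV|_F$ of positive and negative weight. The normal bundle above then
has Euler class
\[
e(\cV^{<0})\,e\big((\cV^{>0})^\vee\big)=\pm\,e_{I,F}.
\]

Let $b\in\CH^\bullet_{\bT}(F)=\HH^\bullet_{\bT}(F,\ZZ)$. Pull it back to
$\hZ_F^+$ and push it forward to $\hZ$. The resulting class $c\in R$ restricts
to $\pm b\,e_{I,F}$ on $\hZ_F$. It restricts to zero on the other components of
$\hZ^\rho$, since they do not meet $\hZ^+_F$. So every element of $\cJ_{I,F}$
arises in this way. The class $c$ is supported on $\hZ_F^+$, and therefore it
restricts to zero on $Z_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:rel}, we have maps
\[
R/\cJ\xrightarrow{\ \kB\ }\CH^\bullet(\MB)\xrightarrow{\ \cl\ }
\HH^\bullet(\MB,\ZZ)\xrightarrow{\ \nu^*\ }\HH^\bullet(\MdR,\ZZ).
\]
Their composite is an isomorphism, by Lemma \ref{L:compat} and Theorem
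\ref{T:dR}. The first map is onto by Proposition \ref{P:gen}. It is therefore an
isomorphism, and $\cl$ is injective. With rational coefficients, the image of
$\cl$ is $\PH^\bullet(\MB)$, again by Proposition \ref{P:gen}. Hence $\nu^*$
maps $\PH^\bullet(\MB)$ isomorphically onto $\HH^\bullet(\MdR,\QQ)$.
\end{proof}

\section{Betti numbers and remaining cases}\label{S:beyond}

The stratification of $Y$ also gives the Betti numbers directly. Let $\ell_i$ be
the number of blocks of $L_i$. A \emph{type} $\mathbf e$ consists of an integer
$|\mathbf e|\geq0$ and, for each $1\le i\le m$, a vector
$e^i\in\ZZ_{\geq0}^{\ell_i}$ with sum $|\mathbf e|$. Put
\[
D(\mathbf e)=(k_0-2)\binom{|\mathbf e|}{2}
+\sum_{i=1}^mk_i\sum_{a<b}e^i_ae^i_b,\qquad
x^{\mathbf e}=x_0^{|\mathbf e|}\prod_{i,a}x_{i,a}^{e^i_a}.
\]
Let $\mathbf d$ be the type with $|\mathbf d|=n$ given by the block sizes of the
$L_i$. We write $\binom{|\mathbf e|}{e^i}_q$ for the $q$-multinomial coefficient
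and $[x^{\mathbf d}]$ for the coefficient of $x^{\mathbf d}$.

\begin{prop}\label{P:Betti}
The polynomial
$P(q)=\sum_j\dim\HH^{2j}(\MdR,\QQ)\,q^j=\sum_j\dim\PH^{2j}(\MB)\,q^j$ is
\[
P(q)=n!\,(1-q)\,q^{D(\mathbf d)}\,[x^{\mathbf d}]\,
\log\sum_{\mathbf e}
\frac{q^{-D(\mathbf e)}\prod_{i=1}^m\binom{|\mathbf e|}{e^i}_q}
{|\mathbf e|!\,(1-q)^{|\mathbf e|}}\;x^{\mathbf e}.
\]
\end{prop}

\begin{proof}
For any non-zero type $\mathbf e$, define $Y(\mathbf e)$ like $Y$, in rank
$|\mathbf e|$ and with flags of types $e^i$. It has dimension $D(\mathbf e)$,
and Lemma \ref{L:Duflot} applies to it. Its equivariant Poincar\'e series for
the full diagonal torus is
$(1-q)^{-|\mathbf e|}\prod_i\binom{|\mathbf e|}{e^i}_q$. Let $P_{\mathbf e}(q)$
be the equivariant Poincar\'e series of $Y(\mathbf e)^\circ$ for the torus
modulo scalars, so that $P=P_{\mathbf d}$.

The stratum $Y(\mathbf e)_\Pi$ is the disjoint union of the products
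$\prod_{I\in\Pi}Y(\mathbf e_I)^\circ$, over all decompositions
$\mathbf e=\sum_{I\in\Pi}\mathbf e_I$ with $|\mathbf e_I|=\#I$. Such a product
has codimension $D(\mathbf e)-\sum_ID(\mathbf e_I)$. By Lemma \ref{L:Duflot},
\[
\frac{q^{-D(\mathbf e)}\prod_i\binom{|\mathbf e|}{e^i}_q}{(1-q)^{|\mathbf e|}}
=\sum_{\Pi,\,(\mathbf e_I)}\ \prod_{I\in\Pi}
\frac{q^{-D(\mathbf e_I)}P_{\mathbf e_I}(q)}{1-q}.
\]
The result follows from the exponential formula for set partitions.
\end{proof}

\begin{exmp}
Take two poles of order two. In rank $2$ we find $P(q)=1+2q$. In rank $3$ the
varieties have dimension $8$, and
\[
P(q)=\frac{(1+q)(1+q+q^2)-9q^4(1+q)+12q^6}{(1-q)^2}
=1+4q+9q^2+15q^3+12q^4 .
\]
\end{exmp}

\begin{rmk}
We used the irregular pole $a_0$ to replace $G$ by a torus. When all poles are
simple this reduction is not available, and we prove nothing about that case of
the purity conjecture. We also do not treat curves of positive genus, irregular
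poles whose leading term has repeated eigenvalues, or the part of the conjecture
of \cite{HMW19} that lies outside the pure cohomology.
\end{rmk}

\end{document}
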